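\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tle}{\trianglelefteq}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Exact Fully Dynamic LIS in $\tOh(n^{1/3})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast the exact length of a longest increasing subsequence (LIS) can be maintained while elements are inserted into and deleted from an array. Gawrychowski and Janczewski [STOC 2021] showed that polylogarithmic time suffices for a $(1+\epsilon)$-approximation. For the exact length, the best published update time is $\tOh(n^{2/3})$,\footnote{$\tOh$ suppresses polylogarithmic factors in $n$.} due to Kociumaka and Seddighin [STOC 2021]. We give a randomised algorithm with worst-case update time $\tOh(n^{1/3})$. Its answers are correct with high probability, also against an adaptive adversary.

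The main ingredient is a deterministic structure for the max-plus product of a vector and a Monge matrix. When all entries of the matrix on one side of a staircase change by one, the structure updates the product in polylogarithmic time, however many corners the staircase has. This lets us follow many single-source computations through the same changing matrices at polylogarithmic cost each.
\end{abstract}

\section{Introduction}

An increasing subsequence of an array $(a_1,\ldots,a_n)$ is given by indices $i_1<\cdots<i_\ell$ with $a_{i_1}<\cdots<a_{i_\ell}$, and the LIS problem asks for the largest possible $\ell$. Patience sorting finds it in $\Oh(n\log n)$ time, which is optimal for comparison-based algorithms~\cite{Fredman}. The same procedure handles elements appended at the end of the array. A change in the middle is much harder to handle, because it may affect everything computed after it.

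\paragraph{Dynamic algorithms.}
In the fully dynamic problem, elements are inserted and deleted at arbitrary places, and $\ell$ has to be reported after each update. Chen, Chu and Pinsker~\cite{CCP} solved it in $\tOh(\ell)$ time per update, which is linear in the worst case. Mitzenmacher and Seddighin~\cite{MS} obtained a constant-factor approximation in $\tOh(n^{\epsilon})$ time. Gawrychowski and Janczewski~\cite{GJ} then gave a $(1+\epsilon)$-approximation in $\Oh(\epsilon^{-5}\log^{11}n)$ time, and pointed to the complexity of the exact problem as the gap that remained. The first exact algorithm with sublinear update time is due to Kociumaka and Seddighin~\cite{KS}. It is randomised and takes $\tOh(n^{2/3})$ time, and we know of no better published bound.

Conditional lower bounds have been published for two harder variants~\cite{GJlower}. With subarray queries, time $\Oh(n^{1/3-\epsilon})$ per operation would contradict the OMv conjecture. With weights, time $\Oh(n^{1/2-\epsilon})$ would contradict the APSP hypothesis, which has since been refuted~\cite{AV}. Neither reduction applies to the problem considered here.

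\paragraph{Related work.}
Like other alignment problems, LIS is a longest path problem in a grid, and distances between the sides of a grid form Monge matrices~\cite{AALM}. Tiskin~\cite{Tiskin} showed how to represent and multiply the matrices arising from LIS in near-linear time, and Gawrychowski, Gorbachev and Kociumaka~\cite{GGK} extended this to all Monge matrices with a sparse core. These techniques underlie the algorithm of~\cite{KS}, static structures for range LIS~\cite{GGK,dGDG}, and the $\tOh(n)$ update time for the longest common subsequence (LCS) of two dynamic strings~\cite{CKM}. The algorithms based on multiplication pay for the size of the matrices each time a product is recomputed.

\paragraph{Our results.}
We halve the exponent of Kociumaka and Seddighin.

\begin{theorem}\label{th:main}
For every constant $C$, there is a randomised algorithm that maintains the exact length of LIS of an array with at most $n$ elements. It preprocesses the initial array in $\tOh(n)$ time and handles each insertion or deletion in $\tOh(n^{1/3})$ worst-case time. On any sequence of at most $n^C$ updates, even if they depend on earlier answers, all answers are correct with probability at least $1-n^{-C}$.
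\end{theorem}

The same bound follows for the exact distance to monotonicity, which is the length of the array minus $\ell$. It also has a consequence for LCS. If every letter occurs at most $d$ times in each of two strings of length at most $n$, then their LCS is the LIS of an array of at most $nd$ matching pairs~\cite{HS}, and one edit inserts or deletes $\Oh(d)$ pairs. So the exact LCS of such strings can be maintained in $\tOh(d^{4/3}n^{1/3})$ time per edit. The case $d=1$ gives the Ulam distance.

\paragraph{Overview of our approach.}
We cut the array into about $n^{1/3}$ slabs of $p\approx n^{2/3}$ elements. At each boundary we store a vector whose $j$-th entry is the LIS of the earlier elements with values at most $j$. The vector after a slab $S$ is the max-plus product of the vector before it and a Monge matrix $M_S$, where $M_S(i,j)$ is the LIS of the elements of $S$ with values in $[i,j]$. An update changes each later vector by one on an interval. If a slab can pass such a change on in $\tOh(1)$ time, then crossing all slabs costs $\tOh(n^{1/3})$. It remains to repair, in $\tOh(\sqrt p)$ time, the slab in which the update happened.

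We cannot store $M_S$ explicitly, because the region in which it changes is bounded by staircases that may have far more than $\sqrt p$ corners. We therefore treat small and large entries separately. Among entries of size $\Oh(\sqrt p)$ the staircases have only $\Oh(\sqrt p)$ corners, and we store these entries. Each larger entry is attained by a subsequence passing through one of $\tOh(\sqrt p)$ sampled points, called hubs, and we store the distances between the hubs and the two sides of the slab. The hubs are random layers, an idea of~\cite{KS}. We sample them within bands of values that have a prescribed LIS and little overlap, in the spirit of the covers of~\cite{GJ}. As a result, $M_S$ is described by only polylogarithmically many explicit Monge matrices.

The distances from a hub are again obtained by multiplying a vector by matrices, namely those of smaller slabs. So there are about $\sqrt p$ vectors, all multiplied by the same matrices, and each update changes these matrices along staircases with about $\sqrt p$ corners. Trees of upper envelopes~\cite{OvL,KMNS} are the usual tool for such products, but their contents depend on the matrix, and repairing one tree per vector at every corner would cost about $p$. Our main tool avoids this. It keeps no information about which row is optimal for which column. Instead, it stores two vectors of dual potentials, as in the Monge transportation problem~\cite{Hoffman}. We show that they determine the optimal rows through a few range sums of the matrix, and that a staircase changes them on only $\Oh(1)$ intervals.

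\paragraph{Organisation of the paper.}
Section~\ref{sec:prel} reformulates the problem in a grid graph, and Section~\ref{sec:product} develops the structure for Monge products. The structure for one slab is described in Section~\ref{sec:slab} and analysed in Section~\ref{sec:analysis}. Section~\ref{sec:dynamic} combines the slabs and proves Theorem~\ref{th:main}.

\section{Preliminaries}\label{sec:prel}

We write $[k]=\{1,\ldots,k\}$, and $\one[\cdot]$ for the indicator of a condition. We work in the word RAM model and access array elements only by comparisons.

\paragraph{Points and toggles.}
The items of a list of length at most $n$ can be given increasing integer labels from a range of size $\Oh(n)$, so that an insertion or deletion takes $\Oh(\log^2 n)$ worst-case time and changes $\Oh(\log^2 n)$ labels~\cite{Willard,BFGKM}. We label the elements twice: in the order of their indices, and in the order of their values, where the later of two equal elements counts as smaller. The array becomes a set of points $(c,h)\in[N]^2$ with distinct \emph{positions} $c$ and distinct \emph{heights} $h$, where $N=\Theta(n)$ is a power of $8$. Increasing subsequences correspond to \emph{chains}, that is, sequences of points increasing in both coordinates.

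A \emph{toggle} inserts or deletes one point, keeping the coordinates distinct. An update of the array takes $\Oh(\log^2 n)$ toggles: we delete all affected points and then insert them with their new labels. So it is enough to support toggles.

\paragraph{Grid graph.}
The vertices are the pairs $(c,h)$ with $0\le c\le N$ and $h\in[N]$. We write $c(v)$ and $h(v)$ for the coordinates of a vertex $v$. Vertical edges $(c,h)\to(c,h+1)$ have weight $0$. The horizontal edge $(c-1,h)\to(c,h)$, said to be at position $c$, has weight $w(c,h)=1$ if $(c,h)$ is a point, and $0$ otherwise. If $v$ is reachable from $u$, then $D(u,v)$ is the largest weight of a path from $u$ to $v$. The points collected by a path form a chain, and every chain lies on a path, so the length of LIS is $D((0,1),(N,N))$.

For $\delta\in\{-1,+1\}$, a \emph{shift} $(c,\tau,\delta)$ adds $\delta$ to $w(c,h)$ for all $h\ge\tau$. We perform every toggle as two shifts. The point $(c,h)$ is inserted by $(c,h,+1)$ and $(c,h+1,-1)$, and deleted by $(c,h+1,+1)$ and $(c,h,-1)$. Between the two shifts we have $w(c,h')=\one[h'\ge h]$. In particular, all weights are always $0$ or $1$.

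We write $u\tle u'$ if $c(u')\le c(u)$ and $h(u')\ge h(u)$. The following crossing argument is standard.

\begin{lemma}\label{lem:cross}
Let $u\tle u'$ and $v\tle v'$. Any path from $u$ to $v'$ shares a vertex with any path from $u'$ to $v$. If both paths exist, then $D(u,v)+D(u',v')\ge D(u,v')+D(u',v)$.
\end{lemma}
\begin{proof}
The first path crosses the rectangle $[c(u),c(v')]\times[h(u'),h(v)]$ from bottom to top, and the second crosses it from left to right, so they meet. For the inequality, exchange the suffixes of two optimal paths at a common vertex.
\end{proof}

\paragraph{Monge matrices.}
Our matrices have integer entries, have $\Oh(N)$ rows and columns, and may be only partially defined. Since we maximise, the usual direction of the Monge inequality is reversed.

\begin{definition}
A matrix $M$ is \emph{Monge} if the following hold. Every row and every column is defined on a nonempty interval, whose endpoints are nondecreasing in the index of that row or column. Whenever $i\le i'$, $j\le j'$ and both $M(i,j')$ and $M(i',j)$ are defined,
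\[ M(i,j)+M(i',j')\ge M(i,j')+M(i',j). \]
\end{definition}

The first condition ensures that the left-hand side is defined. Transposing a matrix, or adding a constant to a row or a column, preserves the Monge property. The product $y=x\otimes M$ is given by $y(j)=\max_i\,(x(i)+M(i,j))$. All maxima and minima range over defined entries.

A \emph{step} $(t,\delta)$ adds $\delta\in\{-1,+1\}$ to all entries of a vector with index at least $t$. We allow $t$ to exceed the last index, in which case nothing changes. A set $U$ of index pairs is \emph{upward closed} if $(i,j)\in U$ implies $(i',j')\in U$ for all $i'\ge i$ and $j'\ge j$. A \emph{unit change} $(U,\delta)$ of a Monge matrix adds $\delta$ to its entries in an upward closed set $U$, and is required to leave the matrix Monge. A set that is upward closed only among the defined entries is identified with its upward closure.

\paragraph{Storing vectors and matrices.}
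A vector is stored in a persistent segment tree whose nodes are created on demand. In $\Oh(\log N)$ time we can add a number to an interval, compute the sum over an interval, and find the first or last minimum in an interval. Copying takes constant time, and a vector with $q$ constant pieces is created in $\tOh(q)$ time.

A matrix is stored in a two-dimensional segment tree with nodes created on demand. It starts as zero, and supports adding a number to a rectangle and summing a rectangle in $\Oh(\log^2 N)$ time. (Adding $a$ to all entries $(i,j)\ge(i_0,j_0)$ contributes $a(i-i_0+1)(j-j_0+1)$ to the prefix sum at such $(i,j)$, so four weighted dominance sums suffice.) Matrices are not persistent, and the values stored at undefined entries are never used. The interval on which a row or column is defined will always be computable in $\tOh(1)$ time. An upward closed set is given by the sorted list of its corners. With $q$ corners, membership takes $\tOh(1)$ time, and a unit change of the stored matrix takes $\tOh(q)$ time.

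\section{Monge Products}\label{sec:product}

This section is independent of LIS. Its goal is the following theorem.

\begin{theorem}\label{th:product}
Let $M$ be a Monge matrix, $x$ an integer vector, and $y=x\otimes M$. A step in $x$ or a unit change of $M$ changes $y$ by a single step of the same sign. There is a deterministic persistent structure that stores $y$ and processes either operation, reporting this step, in $\tOh(1)$ worst-case time. It only reads range sums of $M$, as it was before the operation, and tests membership in the changed set.
\end{theorem}

We call this structure a \emph{product over $M$}. Any number of products can share one stored matrix. A product consists of three vectors: $y$ and
\[ z(i)=\min_j\,(y(j)-M(i,j)),\qquad \sigma(i)=z(i)-x(i). \]
Thus $z$ is the largest input with output $y$, and $\sigma\ge 0$. We also consider the matrix
\[ G(i,j)=y(j)-z(i)-M(i,j)\ge 0, \]
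which is not stored. Its sum over any interval of a row or column is available in $\tOh(1)$ time. Row $i$ is \emph{optimal} for column $j$ if $y(j)=x(i)+M(i,j)$. Since $y(j)-x(i)-M(i,j)=G(i,j)+\sigma(i)$,
\begin{equation}\label{eq:opt}
i\text{ is optimal for }j \iff G(i,j)=0\text{ and }\sigma(i)=0 .
\end{equation}
Every row of $G$ contains a zero by the definition of $z$, and every column contains a zero by~\eqref{eq:opt}. The Monge inequality reads
\begin{equation}\label{eq:G}
G(i,j)+G(i',j')\le G(i,j')+G(i',j)\qquad(i\le i',\ j\le j').
\end{equation}
So if $(i,j')$ and $(i',j)$ are zeros of $G$, then so are $(i,j)$ and $(i',j')$. It follows that the first and the last zero of a row are nondecreasing in the row. Together with~\eqref{eq:opt}, it also follows that the first and the last optimal row are nondecreasing in the column.

\subsection{Finding optimal rows}

\begin{lemma}\label{lem:valley}
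Every row and column of $G$ is nonincreasing up to any of its zeros, and nondecreasing after it. In particular, its zeros form an interval.
\end{lemma}
\begin{proof}
Let $G(i_0,j)=0$ and $i<i'\le i_0$, with $G(i,j)$ defined. We show that $G(i',j)\le G(i,j)$. Choose $j'$ with $G(i',j')=0$. If $j'\ge j$, then~\eqref{eq:G} gives
\[ G(i',j)+G(i_0,j')\le G(i',j')+G(i_0,j)=0, \]
so $G(i',j)=0$. If $j'<j$, then~\eqref{eq:G} gives
\[ G(i,j')+G(i',j)\le G(i,j)+G(i',j')=G(i,j). \]
The other three cases follow by transposing $G$ or reversing the order of both its indices. These operations preserve~\eqref{eq:G} and the presence of a zero in every row and column.
\end{proof}

A sequence of this shape may have long plateaus, so its minimum cannot be found quickly from single entries. This is why we need range sums.

\begin{lemma}\label{lem:zeros}
In $\tOh(1)$ time we can find the interval of zeros of a given row or column of $G$, and the first and last optimal row for a given column.
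\end{lemma}
\begin{proof}
Let $g$ be the row or column. By Lemma~\ref{lem:valley}, $g\le\max\{g(a),g(b)\}$ on any interval $[a,b]$. Hence $g$ is constant on $[a,b]$ exactly when $g(a)=g(b)$ and the sum over $[a,b]$ is $(b-a+1)g(a)$.

Given $a$ with $g(a)>0$, we can therefore binary search for the first $b>a$ with $g(b)\ne g(a)$. The zeros lie after $a$ if and only if such $b$ exists and $g(b)<g(a)$. With this test, a second binary search finds a zero, and two more find the ends of the interval of zeros. By~\eqref{eq:opt}, the optimal rows for a column are the zeros of $\sigma$ within its interval. As $\sigma\ge0$, the first and last of them are found by range minimum queries.
\end{proof}

\subsection{Updating a product}

\begin{proof}[Proof of Theorem~\ref{th:product}]
Consider a unit change $(U,\delta)$. Primes denote the new vectors, while $G$ and optimality refer to the old state.

We start with $y$. Recall that all values are integers. If $\delta=+1$, then $y(j)$ grows by one exactly when $(i,j)\in U$ for some optimal row $i$, or equivalently for the last one. If $\delta=-1$, then $y(j)$ drops by one exactly when $(i,j)\in U$ for all optimal rows $i$, or equivalently for the first one. Otherwise $y(j)$ stays the same. Both conditions are monotone in $j$, because the first and last optimal rows are nondecreasing and $U$ is upward closed. So $y$ changes by a step $(t,\delta)$, and we find $t$ by binary search using Lemma~\ref{lem:zeros}.

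Next we update $z$. Let $\theta_i$ be the first $j$ with $(i,j)\in U$, or $\infty$ if there is none, and let $[a_i,b_i]$ be the interval of zeros in row $i$ of $G$. Then
\[ z'(i)-z(i)=\min_j\,\bigl(G(i,j)+e_i(j)\bigr),\qquad e_i(j)=\delta\,\bigl(\one[j\ge t]-\one[j\ge\theta_i]\bigr). \]
The function $e_i$ vanishes outside $T_i=[\min(t,\theta_i),\max(t,\theta_i))$, and on $T_i$ it is constantly $+1$ or constantly $-1$. In the first case the minimum is $1$ if $[a_i,b_i]\subseteq T_i$, and $0$ otherwise. In the second case it is $-1$ if $[a_i,b_i]$ meets $T_i$, and $0$ otherwise.

Thus $z'(i)-z(i)$ is determined by comparing $t$ with $\theta_i$, and each of $a_i,b_i$ with each of $t,\theta_i$. Now $a_i$ and $b_i$ are nondecreasing in $i$, and $\theta_i$ is nonincreasing. So the outcome of each of the five comparisons changes at most twice as $i$ grows. We locate these changes by binary search, using Lemma~\ref{lem:zeros}. They split the rows into $\Oh(1)$ intervals on which $z'-z$ is constant, and we add these constants to $z$ and to $\sigma$.

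Finally, consider a step $(i_0,\delta)$ in $x$. It has the same effect on $y$ as the unit change of $M$ on all rows $i\ge i_0$, so we run the procedure above for that change. We then move the increment from $M$ to $x$. This applies the step $(i_0,\delta)$ to $z$ and leaves $y$ and $\sigma$ as they are. The structure is persistent because its three vectors are.
\end{proof}

\section{Slab Structure}\label{sec:slab}

A \emph{slab} is an interval $S=(l,r]$ of positions whose width $|S|=r-l$ is a power of two dividing $l$. Its matrix is
\[ M_S(i,j)=D((l,i),(r,j))\qquad(i\le j). \]
It is Monge by Lemma~\ref{lem:cross}, nonincreasing in $i$ and nondecreasing in $j$. In this section and the next we prove the following.

\begin{theorem}\label{th:slab}
Let $S_0$ be a slab of width $p$, let $1\le k=\Oh(N)$, and let $x$ be a vector with $q$ constant pieces. Between two toggles, we can build in $\tOh(p+q)$ time a structure that maintains $x\otimes M_{S_0}$ during the next $k$ toggles in $S_0$. Reading an entry and applying a step to $x$ take $\tOh(1)$ time, and a shift in $S_0$ takes $\tOh(k+p/k)$ time. For any fixed sequence of toggles, these guarantees fail with probability at most $N^{-C'}$, where the constant $C'$ can be chosen freely.
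\end{theorem}

We store the same kind of information for every slab $S=(l,r]$ contained in $S_0$. The points present when the structure is built are called \emph{original}, and a position is \emph{touched} once a toggle there has begun. Let $L_S(i,j)$ be the length of the longest chain of original points of $S$ with heights in $[i,j]$. At most $k$ positions are touched, so
\begin{equation}\label{eq:drift}
|M_S(i,j)-L_S(i,j)|\le k .
\end{equation}

\paragraph{Bands.}
Fix a \emph{scale} $b$. We scan the heights upwards and split them into blocks, closing a block as soon as $L_S$ on it reaches $b$. There are two ways of grouping the blocks into pairs of neighbours, possibly leaving the first or last block alone. They give two partitions of $[N]$ into intervals, called \emph{bands}.

Each partition has at most $|S|/b+1$ bands, and $L_S\le 2b$ on each band. An interval with $L_S<b$ contains no closed block, so it meets at most two blocks. It therefore lies inside a band of one of the two partitions.

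We use the \emph{base scale} $4k$ and the \emph{long scales} $b=8k,16k,\ldots$ with $b\le 2|S|$.

\paragraph{Hubs.}
Consider a band $[\alpha,\beta]$ at a long scale $b$, containing $\nu$ original points of $S$. For $e\in[2b]$, its $e$-th \emph{layer} consists of those of these points at which the longest chain among them ending there has length $e$. No two points of a layer form a chain. We choose $e\in[2b]$ uniformly at random and take the $e$-th layer, unless it has more than $8\nu/b$ points, in which case we take nothing.

The \emph{hubs} of the band are the vertex $(r,\alpha)$, the vertices $(c,h)$ for the chosen points in the order of height, and the vertex $(l,\beta)$. This list is sorted by $\tle$. Concatenating the lists over the bands of one partition gives a \emph{hub sequence} of length $\Oh(|S|/b)$. For every long scale and each of its two partitions, we draw $\Theta(\log N)$ independent hub sequences. In total, $S$ has $\tOh(|S|/k)$ hubs.

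\paragraph{Stored matrices.}
A shift affects all bands above it. We cancel this effect with a potential. For a vertex $v$ with $l\le c(v)\le r$, let $\gamma(v)$ be the total change, since the structure was built, in the weight of the horizontal path from $v$ to $(r,h(v))$. A shift $(c,\tau,\delta)$ in $S$ adds $\delta$ to $\gamma$ on the quadrant
\[ Q=\{v: c(v)<c,\ h(v)\ge\tau\}, \]
so we can store $\gamma$ in the same way as a matrix. Note that $\gamma(r,j)=0$. Let $\gamma_l$ be the vector $\gamma_l(i)=\gamma(l,i)$, and put
\[ \hat D(u,v)=D(u,v)-\gamma(u)+\gamma(v). \]
For each of the two partitions at the base scale we store a \emph{short matrix} $H$, and for each hub sequence we store two \emph{hub matrices} $E$ and $F$:
\begin{align*}
H(i,j)&=\hat D((l,i),(r,j)) && \text{for $i\le j$ in the same band,}\\
E(i,u)&=\hat D((l,i),u) && \text{for a hub $u$ and $i\le h(u)$ in its band,}\\
F(u,j)&=\hat D(u,(r,j)) && \text{for a hub $u$ and $j\ge h(u)$ in its band.}
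\end{align*}
These are $\Oh(\log^2N)$ matrices, and all of them are Monge. Indeed, the first and last hub of each band ensure that no row or column is empty. If the two entries on the right-hand side of the Monge inequality are defined, then all four indices belong to one band, and Lemma~\ref{lem:cross} applies.

\begin{lemma}\label{lem:repr}
With probability at least $1-N^{-C'}$, the following holds before and after every shift, for every slab $S\subseteq S_0$ and all $i\le j$. The number $M_S(i,j)-\gamma_l(i)$ is the largest of the defined values $H(i,j)$ and $E(i,u)+F(u,j)$, taken over all matrices and hubs of $S$.
\end{lemma}
\begin{proof}
Each of these values, plus $\gamma_l(i)$, is the weight of a path from $(l,i)$ to $(r,j)$. So none of them is too large. If $L_S(i,j)<4k$, then $H(i,j)$ is defined for one of the short matrices, and it gives equality.

Otherwise $b/2\le L_S(i,j)<b$ for a long scale $b$, and $[i,j]$ lies inside a band at that scale. Fix a currently optimal path, independently of the random choices. By~\eqref{eq:drift} its weight is at least $b/2-k$, and touched positions contribute at most $k$. So it collects at least $b/2-2k\ge b/4$ original points. They form a chain and hence lie in distinct layers of the band.

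At most $b/8$ layers are too large to be taken. Each hub sequence of this partition therefore has a hub $u$ on the path with probability at least $(b/4-b/8)/(2b)=1/16$, and such a hub gives equality. With sufficiently many sequences, a union bound over the $N^{\Oh(1)}$ choices of a moment, a slab and a pair $i,j$ completes the proof.
\end{proof}

This is the only use of randomness. From now on we assume that the conclusion of Lemma~\ref{lem:repr} holds.

\paragraph{Effect of a shift.}
We say that a pair $(u,v)$ \emph{spans} $\tau$ if $v$ is reachable from $u$ and $h(u)<\tau\le h(v)$.

\begin{lemma}\label{lem:shift}
A shift $(c,\tau,\delta)$ in $S$ changes each value $\hat D(u,v)$ by $0$ or $\delta$, and it changes only pairs that span $\tau$. If it changes $\hat D(u,v)$, then it changes $\hat D(u',v')$ for every pair $(u',v')$ spanning $\tau$ with $u\tle u'$ and $v\tle v'$.
\end{lemma}
\begin{proof}
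Call a path \emph{early} if it enters $Q$ from outside, that is, if it climbs from height $\tau-1$ to height $\tau$ at a vertex with first coordinate less than $c$. The weight of a path from $u$ to $v$ changes by $\delta$ if the path leaves $Q$, and otherwise stays the same. Moreover,
\[ \one[v\in Q]-\one[u\in Q]=\one[\text{the path enters }Q]-\one[\text{the path leaves }Q]. \]
So the weight of the path, minus $\gamma(u)$, plus $\gamma(v)$, changes by $\delta$ if the path is early and by $0$ otherwise. Hence for $\delta=+1$ the value $\hat D(u,v)$ changes exactly when some optimal path is early, and for $\delta=-1$ exactly when all optimal paths are early. This proves the first claim.

For the second, suppose that an optimal path $\pi$ from $u$ to $v$ is early and an optimal path $\pi'$ from $u'$ to $v'$ is not. Then $\pi$ climbs to height $\tau$ strictly to the left of $\pi'$. By Lemma~\ref{lem:cross}, their parts below height $\tau$ share a vertex, and so do their parts at heights at least $\tau$. The subpaths between these two vertices are both optimal, so we may exchange them. This gives an early optimal path from $u'$ to $v'$, which settles the case $\delta=+1$. It also gives an optimal path from $u$ to $v$ that is not early, which settles the case $\delta=-1$.
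\end{proof}

Consider one of the stored matrices. Let $U$ be its \emph{change set}, the set of entries modified by the shift, and let $V$ consist of all entries in rows of height at least $\tau$. By Lemma~\ref{lem:shift}, $U$ is confined to the band containing both $\tau-1$ and $\tau$, if there is one, and $U\cup V$ is upward closed among the defined entries. So the shift amounts to two unit changes, $(U\cup V,\delta)$ followed by $(V,-\delta)$. The intermediate matrix is Monge, as it differs from the new one by constants added to rows.

The vector $\gamma_l$ changes by the step $(\tau,\delta)$. Since $M_S(i,j)=\hat D((l,i),(r,j))+\gamma_l(i)$, Lemma~\ref{lem:shift} also shows that \emph{a shift in $S$ is a single unit change of $M_S$}.

\paragraph{Tracers.}
A \emph{forward tracer} on $S$ maintains $x\otimes M_S$ for some input vector $x$. It consists of the products $(x+\gamma_l)\otimes H$ for both short matrices, and of the products $(x+\gamma_l)\otimes E$ and $((x+\gamma_l)\otimes E)\otimes F$ for every hub sequence. By Lemma~\ref{lem:repr}, $x\otimes M_S$ is the entrywise maximum of the products over the matrices $H$ and $F$. A \emph{backward tracer} maintains $x\otimes M_S^{T}$ in the same way. It keeps $x\otimes H^T$ and $(x\otimes F^T)\otimes E^T$, and adds $\gamma_l$ to their maximum.

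\begin{lemma}\label{lem:tracer}
A tracer supports reading an entry of its output, a step in its input, and copying, each in $\tOh(1)$ time. Given the change sets, it processes a shift in $S$ in $\tOh(1)$ time. When the structure is built, a tracer whose input has $q$ constant pieces can be created in $\tOh(|S|+q)$ time.
\end{lemma}
\begin{proof}
A tracer has $\Oh(\log^2N)$ products. A step in $x$ or $\gamma_l$, or a unit change of a matrix, is handled by Theorem~\ref{th:product}. When one product is the input of another, we pass the reported step on.

To create a tracer, split the heights into $\Oh(|S|+q)$ intervals on which $x$ is constant, such that the height of every original point and every endpoint of a band forms an interval of its own. At this moment $\gamma=0$, and a defined matrix entry depends on a height only through its interval. The same then holds for the vectors $y$, $z$ and $\sigma$ of each product. So we may keep one height from each interval, together with all hubs. On the resulting Monge matrices we compute $y$ and then $z$ by the usual divide and conquer: solve the middle column (or row), and recurse on both sides using the monotonicity of the optimum. This reads $\tOh(|S|+q)$ entries.
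\end{proof}

\paragraph{Sweeps.}
The matrices of $S$ will be maintained using tracers on smaller slabs. Let $|S|\ge2$. A \emph{forward sweep} of $S$ is specified by positions $(c_0,c_1]\subseteq S$ and heights $[\alpha,\beta]$. For a nonnegative input $f$ on $[\alpha,\beta]$, it maintains the output
\[ g(j)=\max_{\alpha\le i\le j}\,\bigl(f(i)+D((c_0,i),(c_1,j))\bigr)\qquad(\alpha\le j\le\beta). \]
Initially $f=0$, so that $g(j)=D((c_0,\alpha),(c_1,j))$. A \emph{backward sweep} is the same object rotated by $180$ degrees. With zero input, it maintains $D((c_0,i),(c_1,\beta))$ for $\alpha\le i\le\beta$.

We will need many sweeps, so we cannot afford to create their tracers from nothing. Let $\rho_{S'}(i)$ be the number of original points of a slab $S'$ with height less than $i$. When the structure is built, we prepare for each slab $S'$ and each $\alpha$ a forward tracer with input $i\mapsto\rho_{S'}(\min(i,\alpha))$. All of them together take $\tOh(|S'|)$ time: we start from the zero input, apply the step $(h+1,+1)$ for the heights $h$ of the points in increasing order, and keep all versions. We prepare backward tracers symmetrically. These \emph{templates} are discarded once the structure is built.

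\begin{lemma}\label{lem:sweep}
When the structure is built, a sweep of $S$ can be created from the templates in time $\tOh(1+\lambda+\min(k,|S|))$, where $\lambda$ is the length of the longest chain in its rectangle. It consists of tracers on $\Oh(\log N)$ disjoint slabs strictly contained in $S$. It supports reading an entry, a step in its input, and copying in $\tOh(1)$ time. Given the change sets of these smaller slabs, it processes a shift in $\tOh(1)$ time.
\end{lemma}
\begin{proof}
We first note that, for a slab $S'$ with at most $K$ touched positions and for $i\le\alpha\le j$,
\begin{equation}\label{eq:ramp}
\rho_{S'}(i)+M_{S'}(i,j)\le\rho_{S'}(\alpha)+K+M_{S'}(\alpha,j).
\end{equation}
To see this, take an optimal path for $M_{S'}(i,j)$ and raise its part below $\alpha$ to height $\alpha$. It can lose only the original points with heights in $[i,\alpha)$, and one unit at each touched position.

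Split $(c_0,c_1]$ into $\Oh(\log N)$ slabs $S_1,S_2,\ldots$, each strictly contained in $S$. Let $f_0=f$, and let $f_s$ be the product of $f_{s-1}$ and the submatrix of $M_{S_s}$ on $[\alpha,\beta]^2$. These vectors are nonnegative, and the last one is $g$. We store all of them. With $K_s=\min(k,|S_s|)$, we keep on $S_s$ a tracer with input
\[ x(i)=\begin{cases}\rho_{S_s}(i)& i<\alpha,\\ \rho_{S_s}(\alpha)+K_s+f_{s-1}(\min(i,\beta))& i\ge\alpha.\end{cases} \]
By~\eqref{eq:ramp}, for $j\ge\alpha$ no row $i<\alpha$ is better than row $\alpha$. So the output of the tracer on $[\alpha,\beta]$ is $\rho_{S_s}(\alpha)+K_s+f_s$.

We create the tracers from left to right. Initially $f_{s-1}$ is nondecreasing with values in $[0,\lambda]$. So the input above is obtained from the template for $\alpha$ by at most $K_s+\lambda$ steps, and the pieces of $f_s$ are then found by binary search.

A step in $f_{s-1}$, or a shift in $S_s$, changes $f_s$ by a single step, by Theorem~\ref{th:product}. After updating the tracer on $S_s$, we find this step by binary search, comparing its output with the stored $f_s$. We apply the step to $f_s$ and continue with $S_{s+1}$.

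Backward sweeps are symmetric. The proof of~\eqref{eq:ramp} is unaffected by the rotation, and adding $\pm1$ to an interval of the input of a tracer takes two steps. The vector $f_s$ is compared only after both of them, so it still changes by a single step.
\end{proof}

Every slab $S$ with $|S|\ge2$ owns the following sweeps, all with zero input.
\begin{itemize}
\item For each hub $u$ of a band $[\alpha,\beta]$, a forward sweep on $(c(u),r]\times[h(u),\beta]$ and a backward sweep on $(l,c(u)]\times[\alpha,h(u)]$. They give $D(u,(r,j))$ and $D((l,i),u)$ within the band.
\item For each band $[\alpha,\beta]$ at the base scale, a forward sweep on $(l,r]\times[\alpha,\beta]$.
\end{itemize}
This is $\tOh(|S|/k+1)$ sweeps. Finally, one forward tracer on $S_0$ maintains the product $x\otimes M_{S_0}$ required by Theorem~\ref{th:slab}.

\section{Analysis of the Slab Structure}\label{sec:analysis}

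Lemma~\ref{lem:tracer} already covers reading an entry and applying a step to $x$. It remains to handle shifts and to build the structure.

\paragraph{Handling a single shift.}
For a shift $(c,\tau,\delta)$, we visit the $\Oh(\log N)$ slabs $S\subseteq S_0$ containing $c$, from the narrowest to the widest. For each of them we do the following.
\begin{enumerate}
\item Update $\gamma$, and compute the change sets of the matrices of $S$ using the sweeps of $S$.
\item Pass the step in $\gamma_l$ to the tracers on $S$. Then take the matrices one at a time. For each of the two unit changes of a matrix, update all products over it or its transpose, and then update the stored matrix.
\item Finish updating every sweep that has a tracer on $S$, as in Lemma~\ref{lem:sweep}.
\end{enumerate}
A sweep of $S$ has at most one tracer on a slab containing $c$, and that slab is narrower than $S$. So the sweeps of $S$ are up to date when we reach $S$. Sweeps of slabs not containing $c$ are unaffected.

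\begin{lemma}\label{lem:changes}
The change sets of the matrices of $S$ have $\tOh(k+|S|/k)$ corners in total, and can be computed in that much time.
\end{lemma}
\begin{proof}
If $|S|=1$, there are only short matrices, each with a single band. By inspecting the four shifts used in toggles, the change set consists of all pairs $i<\tau\le j$ when the toggled point has height $\tau$, and is empty otherwise. So let $|S|\ge2$.

For a hub $u$, the sweeps and $\gamma$ give any new value $F(u,j)$ or $E(i,u)$ in $\tOh(1)$ time, and the old values are still stored. By Lemma~\ref{lem:shift}, $F(u,\cdot)$ changes on a suffix of its defined entries, and $E(\cdot,u)$ on a suffix of its defined entries with $i<\tau$. We find both by binary search. This takes $\tOh(1)$ time and gives $\Oh(1)$ corners per hub.

Now consider a short matrix, and its band $[\alpha,\beta]$ containing $\tau-1$ and $\tau$. If there is no such band, the change set is empty. We need the changes of $M_S(i,j)$ for $\alpha\le i<\tau\le j\le\beta$, as $\gamma_l(i)$ does not change for $i<\tau$. Let $\mu(i)=M_S(i,\tau-1)$. The shift does not affect this vector, so we can read it from the stored matrix. It is nonincreasing, and by~\eqref{eq:drift} its values on $[\alpha,\tau)$ lie in $[0,9k]$. Using binary search, we split $[\alpha,\tau)$ into $\Oh(k)$ intervals on which $\mu$ is constant.

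For $i'\le i<\tau\le j$, monotonicity and the Monge inequality give
\begin{equation}\label{eq:rows}
0\le M_S(i',j)-M_S(i,j)\le\mu(i')-\mu(i),
\end{equation}
both before and after the shift. Hence all rows in one interval change on the same suffix of $[\tau,\beta]$, and it suffices to examine one row $i$ from each interval.

Take a temporary copy of the sweep of the band, and give it the input
\[ f^{(i)}(i')=\mu(\alpha)-\mu(\min(i',i))\ \ge 0. \]
For $j\ge\tau$, row $i$ is optimal: rows $i'<i$ are no better by~\eqref{eq:rows}, and rows $i'>i$ are no better by monotonicity. So the output at $j$ is $\mu(\alpha)-\mu(i)+M_S(i,j)$, with the new value of $M_S$. A binary search against the old row finds the changed suffix. If we process the intervals in increasing order, the successive inputs are obtained from the zero input by $\mu(\alpha)-\mu(\tau-1)\le9k$ steps in total. The time is $\tOh(k)$, and there are $\Oh(k)$ corners.
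\end{proof}

\paragraph{Time complexity.}
We can now add up the costs.

\begin{lemma}\label{lem:time}
A shift takes $\tOh(k+p/k)$ time.
\end{lemma}
\begin{proof}
Fix one of the $\Oh(\log N)$ visited slabs $S$. Computing its change sets and updating its stored matrices takes $\tOh(k+p/k)$ time by Lemma~\ref{lem:changes}. Apart from the one on $S_0$, every tracer on $S$ belongs to a sweep of a slab containing $S$, and there are $\tOh(p/k+1)$ such sweeps. Each costs $\tOh(1)$ time by Lemmas~\ref{lem:tracer} and~\ref{lem:sweep}. Tracers read only stored matrices, so these costs do not multiply across the levels of slabs.
\end{proof}

\begin{lemma}\label{lem:build}
The structure can be built in $\tOh(p+q)$ time.
\end{lemma}
\begin{proof}
We process the slabs from the narrowest to the widest and spend $\tOh(|S|)$ time on a slab $S$. The widths add up to $\Oh(p\log p)$. Slabs of width one are immediate, so let $|S|\ge2$. Recall that $\gamma=0$ at this point.

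Blocks and layers are computed by patience sorting, which processes each point $\Oh(1)$ times per scale. At a long scale $b$ there are $\tOh(|S|/b)$ hubs. The sweeps of each take $\tOh(b)$ time to create, by Lemma~\ref{lem:sweep} with $\lambda\le2b$. Their outputs have $\Oh(b)$ constant pieces, which we write into $E$ and $F$. At the base scale there are $\Oh(|S|/k+1)$ bands, and the sweep of each takes $\tOh(\min(k,|S|))$ time to create.

It remains to fill in a short matrix on a band $[\alpha,\beta]$ with $\nu$ points. The output of its sweep is row $\alpha$, which has at most $\nu+1$ pieces. We write this row into all rows of the band, using one rectangle per piece. Then we take a temporary copy of the sweep. If its input is $i'\mapsto\rho_S(\min(i',i))-\rho_S(\alpha)$, then by~\eqref{eq:ramp} with $K=0$ its output at $j\ge i$ is $\rho_S(i)-\rho_S(\alpha)+M_S(i,j)$.

When $i$ grows to $i+1$, this input changes only if there is a point at height $i$, and then by one positive step. In that case the output also changes by one positive step. Hence, where both are defined, row $i+1$ is row $i$ decreased by one on a prefix. We subtract one on that prefix in all later rows of the band, which is a single rectangle. The band takes $\tOh(\nu+1)$ time in total.

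Finally, the templates on $S$ take $\tOh(|S|)$ time, and the tracer on $S_0$ with input $x$ takes $\tOh(p+q)$ time by Lemma~\ref{lem:tracer}.
\end{proof}

Lemmas~\ref{lem:repr}, \ref{lem:tracer}, \ref{lem:time} and~\ref{lem:build} prove Theorem~\ref{th:slab}.

\section{Fully Dynamic Worst-Case Structure}\label{sec:dynamic}

Let $m=N^{1/3}$ and $p=m^2$, and split the positions into slabs $S_1,\ldots,S_m$ of width $p$. We store the vectors
\[ f_s(j)=D((0,1),(sp,j))\qquad(0\le s\le m). \]
They are nondecreasing, $f_0=0$, and $f_s=f_{s-1}\otimes M_{S_s}$. The length of LIS is $f_m(N)$. For each $S_s$ we keep the structure of Theorem~\ref{th:slab} with $k=\Theta(m\log N)$, so that a shift costs $\tOh(m)$. Two issues remain. The vector $f_{s-1}$ may have too many pieces for a fast rebuild, and the rebuilds have to be spread over time.

\paragraph{Rounding the inputs.}
For the structure of $S_s$, a height is \emph{marked} if it is congruent to $1$ modulo $m$, or if $S_s$ has contained a point of that height since the structure was built. The input of the structure is the rounded vector
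\[ \tilde f_{s-1}(i)=f_{s-1}(i^-),\qquad\text{where $i^-$ is the largest marked height with $i^-\le i$.} \]
At the time of building it has at most $N/m+p=2p$ pieces, so building takes $\tOh(m^2)$ time. Let $\eta_s(j)$ be the weight of the horizontal path across $S_s$ at height $j$. It is computable in $\tOh(1)$ time from the set of points and the current toggle.

\begin{lemma}\label{lem:round}
Before and after every shift,
$f_s(j)=\max\{f_{s-1}(j)+\eta_s(j),\ (\tilde f_{s-1}\otimes M_{S_s})(j)\}$.
\end{lemma}
\begin{proof}
Neither term exceeds $f_s(j)$, since $\tilde f_{s-1}\le f_{s-1}$. Conversely, take an optimal path for $f_s(j)$ and consider its part inside $S_s$. If a toggle is half done, call its position special. The weights at the special position are nondecreasing in the height.

Suppose that the path collects a point of $S_s$ at a position that is not special, and let $h$ be the height of the first such point. Then $h$ is marked. Raising the earlier part of the path within $S_s$ to height $h$ loses no weight, and $f_{s-1}$ is nondecreasing. So $f_s(j)\le f_{s-1}(h)+M_{S_s}(h,j)$, which is at most the second term. If there is no such point, we raise the whole part to height $j$ and obtain the first term.
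\end{proof}

\paragraph{Handling a toggle.}
Before inserting a point of an unmarked height $h$ into $S_s$, we mark $h$. This adds $f_{s-1}(h)-\tilde f_{s-1}(h)$ to $\tilde f_{s-1}$ on the interval from $h$ up to, but excluding, the next marked height. Between toggles there is at most one point of each height, so this difference is at most $m$. Marking therefore takes at most $2m$ steps and $\tOh(m)$ time.

We then perform the two shifts. A shift in $S_s$ is processed by the structure of $S_s$ in $\tOh(m)$ time. It is a unit change of $M_{S_s}$, so $f_s$ changes by a single step. We find this step by binary search, comparing the stored $f_s$ with the formula of Lemma~\ref{lem:round}. A step $(t,\delta)$ in $f_s$ changes $\tilde f_s$ by a step at the first marked height not below $t$. We pass that step to the structure of $S_{s+1}$, find the resulting step in $f_{s+1}$ in the same way, and continue. Each later slab takes $\tOh(1)$ time, so the whole toggle takes $\tOh(m)$ time.

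\paragraph{Deamortisation.}
We use the following known fact~\cite{DS,LO}. Suppose that $m$ counters start at zero, and that in every round the largest one is reset to zero and then at most $m$ units in total are added to the counters. Then no counter ever exceeds $\Oh(m\log m)$.

We divide the toggles into rounds of $m$, and count for each slab its toggles since it was last selected. At the start of a round we select a slab $S_s$ with the largest counter and reset the counter. We also take a snapshot of the points of $S_s$ and of $f_{s-1}$, which is immediate if they are stored persistently.

During the first half of the round we build a new structure for the snapshot in the background, spending $\tOh(m)$ time per toggle. Throughout the round we log the toggles in $S_s$ and the steps of $f_{s-1}$, together with the versions of $f_{s-1}$ needed for marking. During the second half we replay the log on the new structure, at the rate of two logged toggles per toggle. At the end of the round the new structure is up to date and replaces the old one.

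A structure is used until the end of the round in which its slab is next selected. So it sees $\Oh(m\log m)+m$ toggles in its slab, which is at most $k$ for a suitable constant in the definition of $k$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
To initialise the vectors $f_s$, we scan the points from left to right with one persistent vector $f$, initially zero. A point of height $h$ adds one to $f$ on the interval of those $j\ge h$ with $f(j)=f(h)$. We then build the $m$ slab structures in $\tOh(m^2)$ time each, so preprocessing takes $\tOh(n)$ time. An update consists of $\Oh(\log^2n)$ toggles, each taking $\tOh(m)=\tOh(n^{1/3})$ worst-case time.

For a fixed sequence of at most $n^C$ updates, the toggles and the schedule of rebuilds do not depend on our random choices, and $\tOh(n^C)+m$ structures are built. With $C'$ large enough, none of them fails with probability at least $1-n^{-C}$. We stop any update that exceeds the time bound, which can happen only after a failure.

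For an adaptive adversary, fix its random choices and consider the sequence of updates that it produces when given correct answers. This sequence is fixed. If no structure fails on it, then by induction the adversary receives correct answers and produces exactly this sequence. So the same probability bound holds.
\end{proof}

\section{Conclusions and Open Problems}

We have shown that the exact length of LIS can be maintained in $\tOh(n^{1/3})$ worst-case time per update. Theorem~\ref{th:product} uses nothing about LIS, and may be useful in other dynamic programs that are built from Monge matrices and whose weights change by one at a time.

We do not prove that the exponent $1/3$ is optimal. It balances three costs: the number of slabs, the number of hubs in a slab, and the number of corners in a short matrix. It is natural to ask whether this balance can be beaten, and whether the random choice of layers can be avoided. It also remains open whether subarray queries can be supported in $\tOh(n^{1/3})$ time, the bound that appears in the reduction of~\cite{GJlower}.

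\end{document}
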